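# The Connection Problem for Quantum Calogero–Painlevé Equations and the Unitarity Conjecture of Etingof and Kirillov

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the quantum Calogero–Painlevé equation of an arbitrary root system, including the multi-particle quantum Painlevé VI equation with its five couplings. We solve the connection problem for its theta function solutions, for all positive real couplings. The connection matrix consists of values of Macdonald–Koornwinder polynomials multiplied by explicit products of Gamma functions. The monodromy preserves an explicit positive definite Hermitian form. This proves the conjecture of Etingof and Kirillov that the modular group acts unitarily on affine Jack polynomials. The proof rests on a correspondence with a system of Knizhnik–Zamolodchikov type.

## 1 Introduction

The Painlevé transcendents are useful as special functions largely because their connection problem can be solved: the behaviour at one singular point determines explicitly the behaviour at another. K. Takasaki [Ta] extended the Painlevé equations to systems of particles with Calogero interaction, and an isomonodromic formulation of these systems was found in [BCR].

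F. Mobasheramini and M. Bertola [MB] quantized this formulation. Extending work of H. Nagoya [Na], they constructed by $\beta$-integrals some wave functions that are polynomial in the particle positions, and they raised the question of a relation with equations of Knizhnik–Zamolodchikov (KZ) type. In elliptic coordinates their sixth equation becomes the non-stationary Schrödinger equation of the Inozemtsev Hamiltonian, and polynomial solutions become theta functions.

The same equation makes sense for every root system. P. Etingof and A. Kirillov Jr. [EK] called its theta function solutions *affine Jack polynomials*. For coupling $k=1$ these are the characters of affine Lie algebras, whose modular transformations are given by the Kac–Peterson formula [KP]. It was shown in [EK] that the span of the affine Jack polynomials of fixed level is modular invariant, and it was conjectured that the resulting representation is unitary.

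For type $A$ and integer $k$, Kirillov [Ki1, Ki2] used modular tensor categories to obtain an invariant Hermitian form. He expressed the $S$-matrix, in a suitable basis, through Macdonald polynomials at roots of unity. He computed the norms of the natural basis for $\mathfrak{sl}_2$ and left them as a conjecture for $\mathfrak{sl}_n$. Rank one was also treated by integral formulas in [Ha, FSV]. On the algebraic side, I. Cherednik [Ch1, Ch2] constructed finite-dimensional projective representations of $SL_2(\mathbb Z)$ from double affine Hecke algebras, and pointed to a link with the monodromy of his double affine KZ equation. To our knowledge, for general root systems both the conjecture and the connection problem have remained open.

In this article we settle both, for all root systems, all levels and all positive real couplings, and also for the five-parameter Painlevé VI family (Theorem 2.4). No categorical description of the solutions is used. We embed the equation in a flat system of KZ type in $N$ auxiliary variables, and show that its monodromy is given by Cherednik's operators. The modular transformation exchanges two commuting families of monodromy operators, and this determines it.

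This last idea goes back to E. Verlinde [Ve]. The flat system is built from the elliptic Dunkl operators of [BFV, Cha], and is a relative of the KZB connections of [CEE, TY].

Section 2 states the result and Section 3 proves it. The longer computations are collected in the appendix.

## 2 Theta function solutions and their connection matrix

Let $R$ be a reduced irreducible root system in a Euclidean space $V$ of dimension $N$, with Weyl group $W$ and coroots $\alpha^\vee=2\alpha/|\alpha|^2$. The scalar product and $|x|^2=(x,x)$ are extended bilinearly to $V_{\mathbb C}$. We treat two cases together. Each has a level $\ell$ and couplings $k_{\alpha,r}$, $r=0,\dots,3$.

* **Case I.** $R$ is arbitrary, and long roots have $|\alpha|^2=2$. Let $P$ be the weight lattice, $L$ the coroot lattice, $\beta$ the highest root, and $\ell\geq1$ an integer. The coupling $k_{\alpha,0}$ depends only on $|\alpha|$.
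* **Case II.** $R=\{\pm\varepsilon_i,\pm\varepsilon_i\pm\varepsilon_j\}$ with $\varepsilon_i$ orthonormal. Let $P=L=\mathbb Z^N$, $\beta=\varepsilon_1$, and $\ell=2m$ with $m\geq1$ an integer. For long roots $k_{\alpha,0}=k$. For the roots $\pm\varepsilon_i$, which we call *special*, $k_{\alpha,r}=g_r$.

The couplings just listed are positive real numbers, and all others vanish. **A prime on a quantity means that $g_1$ and $g_3$ are exchanged.** In Case I the prime has no effect.

We write $e(z)=e^{2\pi iz}$, $p=e(\tau)$ and $e^\mu=e((\mu,x))$. Define $\rho,h,\kappa,q$ by
$$\rho=\tfrac12\sum_{\alpha>0}(k_{\alpha,0}+k_{\alpha,1})\alpha,\qquad \sum_{\alpha>0,\,r}k_{\alpha,r}(\alpha,x)^2=h|x|^2,\qquad \kappa=\ell+h,\qquad q^z=e(z/\kappa).$$
Let $\Omega_+$ be the set of dominant $b\in V$ with $(\beta^\vee,b)\le\ell$. It is a fundamental alcove of $W\ltimes\ell L$, and $\Omega=W\Omega_+$ is the Voronoi cell of $\ell L$. Put $P_\ell=P\cap\Omega_+$, and let $\lambda^*$ be the dominant element of $-W\lambda$.

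Bounding each term of $2h=\sum_{\tilde\alpha>0,r}k_{\tilde\alpha,r}(\tilde\alpha,\alpha)(\tilde\alpha,\alpha^\vee)$ from below gives
$$h\ge(\alpha,\rho)+\tfrac12k_{\alpha,0}|\alpha|^2,\tag{2.1}$$
with equality for $\alpha=\beta$ in Case I. In Case II, $h=(\beta^\vee,\rho)+g_2+g_3$. In both cases it follows that
$$\rho\in\operatorname{int}\tfrac h\ell\Omega_+,\qquad \Omega_++\rho\subset\operatorname{int}\tfrac\kappa\ell\Omega_+ .\tag{2.2}$$

**The equation.** Let $\vartheta_0,\dots,\vartheta_3$ be Jacobi's functions $\theta_1,\dots,\theta_4$. They vanish at $\omega_r=0,\frac12,\frac{1+\tau}2,\frac\tau2$ respectively. Let $\eta$ be Dedekind's function and $\partial^2$ the Laplacian in $x$. The quantum Calogero–Painlevé equation is
$$4\pi i\kappa\,\partial_\tau\psi=H\psi,\qquad H=\partial^2-\sum_{\alpha>0,\,r}k_{\alpha,r}(k_{\alpha,r}-1)|\alpha|^2\,\wp((\alpha,x)+\omega_r).\tag{2.3}$$
Put $\delta=\prod_{\alpha>0,r}\big(\vartheta_r((\alpha,x))/\eta\big)^{k_{\alpha,r}}$. For $y\in V_{\mathbb C}$, let $\Theta(y)$ be the space of entire functions of $x$ satisfying
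$$f(x+c)=f(x),\qquad f(x+\tau c)=e\big(-\tfrac12\ell\tau|c|^2-(c,\ell x-y)\big)f(x),\qquad c\in L .$$
We denote by $\mathrm{Sol}$ the space of holomorphic $f(x,\tau)$ with values in $\Theta(0)^W$ such that $\psi=\delta f$ solves (2.3).

By the modular properties of $\vartheta_r$ and $\wp$, the operator
$$(\mathsf Sf)(x,\tau)=(-i\tau)^{-N/2}\,e\big(-\ell|x|^2/2\tau\big)\,f(x/\tau,-1/\tau)$$
maps $\mathrm{Sol}'$ to $\mathrm{Sol}$, and $(\mathsf S^2f)(x,\tau)=f(-x,\tau)$. Likewise $(\mathsf Tf)(x,\tau)=f(x,\tau+1)$ maps solutions to solutions, exchanging $g_2$ and $g_3$.

**Example 2.1** (quantum Painlevé VI). In Case II put
$$z_i=\frac{\wp(x_i)-\wp(\omega_3)}{\wp(\omega_1)-\wp(\omega_3)},\qquad t=\frac{\theta_2(0)^4}{\theta_3(0)^4},\qquad f=\Phi\prod_i\vartheta_0(x_i)^{2m}.$$
Then $f\in\Theta(0)^W$ means that $\Phi$ is a symmetric polynomial of degree at most $m$ in each $z_i$. After a factor depending only on $t$ is removed, (2.3) becomes (Appendix A.4)
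$$\begin{aligned}\kappa\,t(t-1)\partial_t\Phi={}&\sum_i z_i(z_i-1)(z_i-t)\Big[\partial_{z_i}^2+\Big(\frac{g_3+\frac12}{z_i}+\frac{g_1+\frac12}{z_i-1}+\frac{g_2+\frac12-\kappa}{z_i-t}+\sum_{j\ne i}\frac{2k}{z_i-z_j}\Big)\partial_{z_i}\Big]\Phi\\&+m\big(g_0+m-\tfrac12\big)\sum_iz_i\,\Phi .\end{aligned}\tag{2.4}$$
This is the sixth radial equation of [MB] with $\hbar=1/\kappa$, up to a scalar term, a renaming of parameters and conjugation by a power of the Vandermonde determinant. The operator $\mathsf S$ connects $t=1$ with $t=0$. The monodromies around these points are $\mathsf S\mathsf T^2\mathsf S^{-1}$ and $\mathsf T^2$.

**The basis at $p=0$.** For $\lambda\in P\cap\Omega$ put
$$\mathfrak m_\lambda=\sum_{\mu\in W\lambda+\ell L}e^\mu\,p^{(|\mu|^2-|\lambda|^2)/2\ell}.$$
We write $(\mu,j)\preceq\lambda$ if $(\mu,j)$ lies on or above the convex hull of the exponents of $\mathfrak m_\lambda$. A series is *dominated by $\lambda$* if it contains only monomials $e^\mu p^j$ with $(\mu,j)\preceq\lambda$. Set
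$$d_\lambda=\frac{|\lambda+\rho|^2}{2\kappa}-\sum_{\alpha>0,\,r}\frac{k_{\alpha,r}(k_{\alpha,r}-1)|\alpha|^2}{24\kappa}-\sum_{\alpha>0}\frac{2k_{\alpha,0}+2k_{\alpha,1}-k_{\alpha,2}-k_{\alpha,3}}{24}.$$

**Lemma 2.2.** *For $\lambda\in P_\ell$ there is a unique $J_\lambda\in\mathrm{Sol}$ such that $p^{-d_\lambda}J_\lambda$ is a series in $p^{1/2}$ dominated by $\lambda$ in which $e^\lambda p^0$ has coefficient $1$. The $J_\lambda$ form a basis of $\mathrm{Sol}$. They depend continuously on the couplings, also when these tend to zero.*

The proof is in Appendix A.2. In Case I with equal couplings, the $J_\lambda$ are the normalized affine Jack polynomials of [EK], up to a common real power of $\eta$.

### 2.1 The connection formula

For $\alpha\in R$ and $j\in\mathbb Z$ put $\nu=|\alpha|^2/2\kappa$ and
$$a_j=\nu\big(k_{\alpha,0}+(-1)^jk_{\alpha,1}\big),\qquad \tilde a_j=\nu\big(k_{\alpha,3}+(-1)^jk_{\alpha,2}\big),\qquad \chi_j=\nu\big((\alpha^\vee,\rho)+j\big).$$
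The dependence of these numbers on $\alpha$ is suppressed. Define
$$A_{\alpha,j}(\chi)=\frac{\sin\pi(\chi+a_j)}{\sin\pi\chi}\cdot\frac{\cos\pi(\chi+\tilde a_j)}{\cos\pi\chi},\qquad C_{\alpha,j}(\chi)=\frac{\Gamma(\chi)}{\Gamma(\chi-a_j)}\cdot\frac{\Gamma(\frac12+\chi)}{\Gamma(\frac12+\chi-\tilde a_j)} .$$
For non-special roots $\tilde a_j=0$, and the fractions containing it are understood to be $1$. Euler's reflection formula gives
$$\frac{C_{\alpha,j}(-\chi)}{A_{\alpha,j}(\chi)}=\frac{\Gamma(1+\chi+a_j)}{\Gamma(1+\chi)}\cdot\frac{\Gamma(\frac12+\chi+\tilde a_j)}{\Gamma(\frac12+\chi)} .\tag{2.5}$$

**Lemma 2.3.** *Let $\alpha>0$, let $j_\alpha$ be the maximum of $(\alpha^\vee,\cdot)$ on $\Omega_+$, and let $0\le j\le j_\alpha$.*

1. *We have $0<\chi_j<1$, and $\chi_j<\frac12$ if $\alpha$ is special. The right side of (2.5) is finite and positive at $\chi=\pm\chi_j$.*
2. *$A_{\alpha,j}(\chi_j)>0$ if $j<j_\alpha$, and $A_{\alpha,j}(-\chi_j)>0$ if $j>0$.*
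3. *$A_{\alpha,0}(-\chi_0)=0$ if $\alpha$ is simple, and $A_{\beta,\ell}(\chi_\ell)=0$.*

*Proof.* We have $(\alpha^\vee,\rho)\ge k_{\alpha,0}+k_{\alpha,1}$, with equality for simple $\alpha$. So $\chi_j\ge|a_j|$, strictly if $j>0$.

If $\alpha$ is not special, then $(\alpha,\cdot)\le\ell$ on $\Omega_+$, and (2.1) gives $\chi_j\le1-a_j$. If $\alpha$ is special, then $\chi_j\le\frac12-\tilde a_0$ and $|\tilde a_j|\le\tilde a_0=\tilde a_\ell$. Both upper bounds are strict for $j<j_\alpha$, and are attained at $(\alpha,j)=(\beta,\ell)$. All the claims follow. ∎

Hence the following products are finite and positive for $\lambda\in P_\ell$. Both run over $\alpha>0$ and $0\le j<(\alpha^\vee,\lambda)$:
$$\Delta_\lambda=\prod\frac{A_{\alpha,j}(\chi_j)}{A_{\alpha,j+1}(-\chi_{j+1})},$$
$$G_\lambda=\prod\frac{\Gamma(\chi_j)\,\Gamma(1-\chi_{j+1}+a_{j+1})}{\Gamma(\chi_j+a_j)\,\Gamma(1-\chi_{j+1})}\cdot\frac{\Gamma(\frac12+\chi_j)\,\Gamma(\frac12-\chi_{j+1}+\tilde a_{j+1})}{\Gamma(\frac12+\chi_j+\tilde a_j)\,\Gamma(\frac12-\chi_{j+1})}.$$
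They are invariant under $\lambda\mapsto\lambda^*$.

**Macdonald–Koornwinder polynomials.** An *affine root* $\hat\alpha=\alpha^\vee+n$, $n\in\mathbb Z$, is the function $b\mapsto(\alpha^\vee,b)+n$. We attach to it $\nu$, $a=a_n$, $\tilde a=\tilde a_n$, $A_{\hat\alpha}=A_{\alpha,n}$ and $C_{\hat\alpha}=C_{\alpha,n}$. These data are invariant under $\widehat W=W\ltimes P$.

Let $B=\{b:0<(\alpha^\vee,b)<1\text{ for all }\alpha>0\}$, with simple affine roots $\hat\alpha_0,\dots,\hat\alpha_N$ and reflections $s_0,\dots,s_N$. On the span of the functions $\gamma\mapsto q^{(\varpi,\gamma)}$, $\varpi\in P$, consider the operators
$$(T_if)(\gamma)=t_if(\gamma)+A_{\hat\alpha_i}\big(\nu\hat\alpha_i(\gamma)\big)\big(f(s_i\gamma)-f(\gamma)\big),\qquad t_i=e^{\pi i(a+\tilde a)}.\tag{2.6}$$
For dominant $\varpi$ take a reduced expression of the translation, $t(\varpi)=\pi s_{i_n}\cdots s_{i_1}$ with $\pi B=B$. Put $Y^\varpi=\pi T_{i_n}\cdots T_{i_1}$.

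We use the following results of Cherednik, Noumi, Sahi and van Diejen; see [Ma, Chapters 4 and 5]. The $Y^\varpi$ extend to an action of $P$. For $W$-invariant $f$, the operator $f(Y)$ is triangular on orbit sums. Its monic eigenfunctions are the Macdonald polynomials $P_\lambda$ in Case I and the Koornwinder polynomials in Case II:
$$f(Y)P_\lambda=f(-\lambda-\rho')P_\lambda.\tag{2.7}$$
By (2.2) these joint eigenvalues are distinct for $\lambda\in P_\ell$, so such $P_\lambda$ are well defined at our parameters. They have real coefficients, and $P_{\lambda^*}(\gamma)=P_\lambda(-\gamma)$. The evaluation and duality formulas read
$$P_\lambda(-\rho)=\prod_{\alpha>0}\prod_{j=0}^{(\alpha^\vee,\lambda)-1}A'_{\alpha,j}(\chi_j')>0,\qquad \frac{P_\lambda(-\mu-\rho)}{P_\lambda(-\rho)}=\frac{P'_\mu(-\lambda-\rho')}{P'_\mu(-\rho')}.\tag{2.8}$$
In Case II the Koornwinder parameters are $q$, $q^k$, and
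$$q^{(g_0+g_1)/2},\qquad -q^{(g_2+g_3)/2},\qquad q^{(1+g_0-g_1)/2},\qquad -q^{(1+g_3-g_2)/2}.$$

**Theorem 2.4.** *Let the couplings be arbitrary positive real numbers. Put $\|J_\mu\|=G_\mu/\sqrt{\Delta_\mu}$ and $Z=\sum_{\mu\in P_\ell}\Delta_\mu$. Then $\mathsf SJ'_\lambda=\sum_{\mu\in P_\ell}S_{\lambda\mu}J_\mu$, where*
$$S_{\lambda\mu}=K\,\frac{G'_\lambda\,\Delta_\mu}{G_\mu}\,\frac{P_\lambda(-\mu-\rho)}{P_\lambda(-\rho)},\qquad K=\frac1{\sqrt Z}\prod_{\mu\in P_\ell}\Big(256^{\,d_\mu-d'_\mu}\frac{\|J_\mu\|}{\|J'_\mu\|}\Big)^{1/|P_\ell|}.\tag{2.9}$$
*Give $\mathrm{Sol}$ the positive definite Hermitian form in which the $J_\mu$ are orthogonal with norms $\|J_\mu\|$.*

1. *In Case I we have $K=Z^{-1/2}$, and $\mathsf S$ and $\mathsf T$ are unitary. In particular the conjecture of Etingof and Kirillov holds.*
2. *In Case II, $\mathsf S$ is a multiple of an isometry, and the monodromy of the quantum Painlevé VI equation on $\mathrm{Sol}$ is unitary.*

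**Remark 2.5.** For unit couplings in Case I, $G_\lambda$ is the quantum dimension and $\Delta_\lambda=G_\lambda^2$, so (2.9) is the Kac–Peterson formula. For $N=m=1$, equation (2.4) reduces to the hypergeometric equation, and $S_{01}/S_{00}$ agrees with Gauss's connection formula. In general the formula for $S_{\lambda\mu}/S_{00}$ extends to generic complex couplings, since both sides are meromorphic for $\kappa\neq0$.

## 3 Isomonodromic formulation of the quantum equations

Introduce an auxiliary variable $y\in V_{\mathbb C}$ and put
$$\phi_r(u,v)=\frac{\vartheta_r(u-v)\,\partial\vartheta_0(0)}{\vartheta_r(u)\,\vartheta_0(-v)},\qquad \phi_\alpha=\sum_rk_{\alpha,r}\,\phi_r\big((\alpha,x),(\alpha^\vee,y)\big).$$
With $s_\alpha$ acting on $x$ only, define
$$D_\xi=\partial_\xi-\sum_{\alpha>0}(\alpha,\xi)\phi_\alpha s_\alpha,\qquad M=\partial^2-\sum_{\alpha>0}|\alpha|^2\Big(\sum_rk_{\alpha,r}^2\,\wp((\alpha,x)+\omega_r)+(\partial_u\phi_\alpha)s_\alpha\Big).$$
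The $D_\xi$ are the elliptic Dunkl operators. Write $D_i$ for their values on an orthonormal basis. It is known that
$$[D_\xi,D_{\tilde\xi}]=0,\qquad \sum_iD_i^2=M+U(y,\tau)\tag{3.1}$$
for a scalar function $U$; see [BFV] for Case I and [Cha] for both cases. We study the system
$$(\kappa\,\partial^y_\xi+D_\xi)\,\delta F=0,\qquad(4\pi i\kappa\,\partial_\tau-M)\,\delta F=0,\tag{3.2}$$
in which reflections commute with $\delta$ by convention. It is singular on the *mirrors* $(\alpha^\vee,y)\in\mathbb Z+\tau\mathbb Z$.

**Theorem 3.1.** *System (3.2) is a flat connection on the vector bundle with fibres $\Theta(y)$. For $w\in W$ and $\varpi\in P$ it has the symmetries*
$$(wF)(x,y)=F(w^{-1}x,w^{-1}y),\qquad (X^\varpi F)(x,y)=F(x,y-\varpi),$$
$$(t(\varpi)F)(x,y)=e\Big((\varpi,x)-\frac{(\varpi,y)}\kappa+\frac{\tau|\varpi|^2}{2\kappa}\Big)F(x,y-\tau\varpi).$$
*The operator*
$$(\mathsf SF)(x,y,\tau)=(-i\tau)^{-N/2}\,e\Big(-\frac{\ell|x|^2-2(x,y)+|y|^2/\kappa}{2\tau}\Big)F\Big(\frac x\tau,\frac y\tau,-\frac1\tau\Big)$$
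*maps solutions of the primed system to solutions of (3.2), and $\mathsf SX^\varpi=t(\varpi)\mathsf S$.*

The proof is in Appendix A.1. The operators $w$ and $t(\varpi)$ define an action of $\widehat W$. It conjugates the $X^\varpi$ in the same way as it transforms the functions $q^{(\varpi,\gamma)}$.

Until Section 3.3 the couplings are *generic*, that is, outside a countable union of proper analytic subsets. Then:

> (G) The points $\hat w(-\rho)$, $\hat w\in\widehat W$, are pairwise incongruent modulo $\kappa L$.

Indeed, suppose that $(\mu-w\rho)-(\tilde\mu-\tilde w\rho)=(\ell+h)c$ holds identically in the couplings. Then $\tilde w\rho-w\rho=hc$. By (2.2) this forces $c=0$ and $w=\tilde w$, and hence $\mu=\tilde\mu$.

### 3.1 Series solutions and their monodromy

Write $y=\zeta+\tau b$ with $\zeta,b\in V$. For $\hat\alpha_i=\alpha^\vee+n$ put $v_i=(\alpha^\vee,y)+n\tau$ and $p_i=e(v_i/2)$. The tube $\{b\in B\}$ contains no mirror, and it is the universal cover of the punctured polydisc $0<|p_i|<1$. Let $\mathcal F$ be the space of solutions of (3.2) on this tube.

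The walls of $\Omega$ are zero sets of affine roots. Hence $\Lambda=\{\mu\in P:\mu-B\subset\Omega\}$ is a set of representatives of $P/\ell L$. For $\mu\in\Lambda$ there is a unique $w\in W$ such that $\hat w=t(\mu)w$ satisfies $\hat w^{-1}B\subset\Omega_+$. Thus $\Lambda$ is in bijection with
$$\mathcal E=\{\gamma=\hat w(-\rho):\ \hat w\in\widehat W,\ \hat w^{-1}B\subset\Omega_+\}.$$

We use the frame
$$\Theta_\mu=\sum_{c\in L}e^{\mu+\ell c}\,e\big(\tau(\mu,c)+\tfrac12\tau\ell|c|^2-(c,y)\big),\qquad\mu\in\Lambda.$$
The coordinates of a section in this frame are its Fourier coefficients at $\mu\in\Lambda$.

The function $(\mu-b,c)+\frac12\ell|c|^2$ is nonnegative on $B$. So $\Theta_\mu$ is a power series in $p_0,\dots,p_N$ with constant term $e^\mu$. By the product formulas for $\vartheta_r$, the $\phi_\alpha$ are power series in these variables too.

Therefore (3.2) has logarithmic poles along $p_i=0$. Its coefficient matrices are holomorphic in the $p_i$ wherever $|p|<1$, away from the mirrors. By the symmetry $X^\varpi$, they contain only monomials $e((c,y)+j\tau)$ with $c\in L$. All series below are in these monomials.

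At the origin of the polydisc, $\delta^{-1}D_\xi\delta/2\pi i$ becomes Cherednik's operator
$$\mathsf d_\xi=\frac{\partial_\xi}{2\pi i}+\sum_{\alpha>0}(\alpha,\xi)\Big(\frac{k_{\alpha,0}}{1-e^{-\alpha}}+\frac{k_{\alpha,1}}{1+e^{-\alpha}}\Big)(1-s_\alpha)-(\rho,\xi).$$
These operators are triangular on the monomials $e^\mu$, $\mu\in P$. The diagonal entry is $(\mu-w\rho,\xi)$, where $w^{-1}(B-\mu)$ is dominant [Op2]. So on the span of $\{e^\mu\}_{\mu\in\Lambda}$ their joint spectrum is $\mathcal E$, and it is simple. We normalize the eigenvectors by $E_\gamma(0)=1$. This is possible generically, since $E_\gamma=e^\mu$ at zero coupling.

**Lemma 3.2.** *There is a constant $c_0$ such that $\mathcal F$ has a basis*
$$\Phi_\gamma=\Pi_\gamma\cdot\big(E_\gamma+O(p_0,\dots,p_N)\big),\qquad \Pi_\gamma=e\Big(-\frac{(\gamma,y)}\kappa+\tau\Big(\frac{|\gamma|^2}{2\kappa}+c_0\Big)\Big),\qquad\gamma\in\mathcal E.\tag{3.3}$$
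*It satisfies $X^\varpi\Phi_\gamma=q^{(\varpi,\gamma)}\Phi_\gamma$. If $\gamma$ corresponds to $\mu\in\Lambda$, then $\Phi_\gamma/\Pi_\gamma$ is dominated by $\mu$ for fixed $y$.*

*Proof.* By (3.1), $\Pi_\gamma E_\gamma$ solves the system with coefficients frozen at the origin. By (G), no two exponents differ by the exponent of an admissible monomial. The Frobenius method for flat logarithmic connections then gives the convergent series (3.3). Domination is proved in Appendix A.2. ∎

Property (G) has a second consequence. If some of the $p_i$ are set to zero, the $y$-equations make sense for series with coefficients in $\mathbb C[P]$. *A solution of the form (3.3) on such a face is determined by its leading coefficient.*

Define an operator $T_i$ on $\mathcal F$ as follows. Continue $F$ to the tube $\{b\in s_iB\}$ through the interval $0<v_i<1$, and then apply $s_i\in\widehat W$.

**Lemma 3.3.** *Let $\gamma\in\mathcal E$, $\chi=\nu\hat\alpha_i(\gamma)$, $A=A_{\hat\alpha_i}$ and $C=C_{\hat\alpha_i}$. Then*
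$$T_i\Phi_\gamma=\big(t_i-A(\chi)\big)\Phi_\gamma+A(-\chi)\frac{C(-\chi)}{C(\chi)}\,\Phi_{s_i\gamma},$$
*where the last term is omitted if $s_i\gamma\notin\mathcal E$.*

The proof is in Appendix A.3. We now remove the factor $C(-\chi)/C(\chi)$ by rescaling. For a family of functions $\mathsf f=(\mathsf f_{\alpha,j})$, a point $\gamma=\hat w(-\rho)\in\mathcal E$ and any $b\in B$, put
$$n_{\mathsf f}(\gamma)=\prod_{\alpha>0}\ \prod_{0<j<(\alpha^\vee,\hat w^{-1}b)}\frac{\mathsf f_{\alpha,j}(-\chi_j)}{\mathsf f_{\alpha,j}(\chi_j)},\qquad [\mathsf f]_\lambda=\prod_{\alpha>0}\prod_{j=0}^{(\alpha^\vee,\lambda)-1}\frac{\mathsf f_{\alpha,j+1}(\chi_{j+1})}{\mathsf f_{\alpha,j}(-\chi_j)} .$$
We use only $\mathsf f=C$ and $\mathsf f=A^-$, where $A^-(\chi)=A(-\chi)$. All factors are then finite and nonzero by Lemma 2.3.

The alcoves $\hat w^{-1}B$ and $\hat w^{-1}s_iB$ are separated only by the wall of $\hat w^{-1}\hat\alpha_i$, and $\hat\alpha_i(\gamma)=(\hat w^{-1}\hat\alpha_i)(-\rho)$. Hence
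$$n_{\mathsf f}(s_i\gamma)/n_{\mathsf f}(\gamma)=\mathsf f_{\hat\alpha_i}(-\chi)/\mathsf f_{\hat\alpha_i}(\chi)\qquad\text{if }s_i\gamma\in\mathcal E.\tag{3.4}$$
In this case $A(\chi)\neq0$. If $s_i\gamma\notin\mathcal E$, the wall bounds $\Omega_+$, and $A(\chi)=0$ by Lemma 2.3(3).

Write $\hat w=w\,t(-\lambda)$. Then $\lambda\in P_\ell$ and $\gamma=-w(\lambda+\rho)$. We also have
$$n_{\mathsf f}(\gamma)\,[\mathsf f]_\lambda\prod_{\alpha>0}\mathsf f_{\alpha,0}(-\chi_0)=\prod_{\alpha>0}\mathsf f_{\alpha,0}\big((\alpha,\gamma)/\kappa\big).\tag{3.5}$$
To see this, put $j=(\alpha^\vee,\lambda)$, which is even for special $\alpha$. The factors belonging to $\alpha$ on the left telescope to $\mathsf f_{\alpha,0}(-\chi_j)$ if $w\alpha>0$, and to $\mathsf f_{\alpha,0}(\chi_j)$ if $w\alpha<0$. This is the factor of the positive root $\pm w\alpha$ on the right.

For a function $f$ on $\mathcal E$ put
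$$F_f=\sum_{\gamma\in\mathcal E}f(\gamma)\,n_C(\gamma)\,\Phi_\gamma.$$
Every element of $\mathcal F$ extends from $\{\zeta\in B,\ b\in B\}$ to the *dual tube* $\{\zeta\in B\}$. The dual tube contains no mirror and is preserved by $t(\varpi)$.

**Lemma 3.4.** *We have $T_iF_f=F_{T_if}$, with $T_if$ given by (2.6). On the dual tube, $t(\varpi)F_f=F_{Y^\varpi f}$.*

*Proof.* The first claim follows from Lemma 3.3 and (3.4). If $\pi B=B$, then $\pi\Phi_\gamma=\Phi_{\pi\gamma}$ by the normalization $E_\gamma(0)=1$, and $n_C(\pi\gamma)=n_C(\gamma)$. So $\pi F_f=F_{\pi f}$.

It suffices to prove the second claim for dominant $\varpi$. The product $\pi T_{i_n}\cdots T_{i_1}$ continues a solution along the gallery $B,\ s_{i_1}B,\ \dots,\ B-\varpi$, and then applies $t(\varpi)$. Each wall crossed belongs to an affine root that is positive on $B$ and negative on $B-\varpi$. Its gradient $\alpha^\vee$ is therefore positive. The wall is crossed at $0<(\alpha^\vee,\zeta)<1$, and this condition holds when $\zeta$ is kept in $B$. ∎

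### 3.2 Regular solutions

Put $\Xi(y)=\prod_{\alpha>0}\sin^{a_0+\tilde a_0}(\pi v/2)\cos^{a_0-\tilde a_0}(\pi v/2)$, where $v=(\alpha^\vee,y)$. Call a solution $F$ *regular* if $\Xi F$ extends holomorphically and $W$-invariantly to a neighbourhood of $y=0$.

The operator $M$ is holomorphic at $y=0$, where $\partial_u\phi_r=-\wp(u+\omega_r)+4\pi i\,\partial_\tau\log\eta$. On $W$-invariant functions it becomes $H-4\pi iNh\,\partial_\tau\log\eta$. So for regular $F$,
$$\operatorname{res}F:=\eta^{Nh/\kappa}\,(\Xi F)|_{y=0}\ \in\ \mathrm{Sol}.$$
The operator $\mathsf S$ preserves regularity. Since $\sum_{\alpha>0}(a_0+\tilde a_0)=Nh/2\kappa$, it commutes with $\operatorname{res}$ up to a nonzero constant.

**Theorem 3.5.** *The map $\operatorname{res}$ is an isomorphism from the regular solutions of (3.2) onto $\mathrm{Sol}$. The regular solutions are the $F_f$ with $f$ the restriction of a $W$-invariant function, and*
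$$\operatorname{res}F_f=\mathrm{const}\cdot\sum_{\mu\in P_\ell}f(\mu+\rho)\,\frac{\Delta_\mu}{G_\mu}\,J_\mu ,\tag{3.6}$$
*with a nonzero constant independent of $f$.*

*Proof.* The half-turns $T_1,\dots,T_N$ generate the braid group of $W$. By the local description of solutions at a mirror (Appendix A.3) and Hartogs' theorem, $F$ is regular exactly when $T_iF=t_iF$ for $1\le i\le N$.

By Lemma 3.4 this says that $f(s_i\gamma)=f(\gamma)$ whenever both points lie in $\mathcal E$. The alcoves of the convex set $\Omega_+$ with a given vertex $\lambda$ are connected by galleries. So the condition says that $f$ is constant on each set $\mathcal E_\lambda=\mathcal E\cap(-W(\lambda+\rho))$.

Now let $f$ be the indicator function of $\mathcal E_\lambda$. The function $p^{-|\lambda+\rho|^2/2\kappa-c_0}\,\Xi F_f$ is holomorphic in $(y,p^{1/2})$ near $(0,0)$ outside a set of codimension two, and hence everywhere nearby. It is dominated by $\lambda^*$, by Lemma 3.2. Let $\Psi(x,y)$ be its value at $p=0$.

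Let $I$ be a $W$-invariant polynomial. Then $I(\mathsf d)$ commutes with the $\mathsf d_\xi$ and the $s_\alpha$. Uniqueness on the face $p_0=0$ therefore gives
$$I(\mathsf d)\Psi=I(-\lambda-\rho)\Psi.$$
In particular $\Psi(x,0)$ is a multiple of the monic Heckman–Opdam Jacobi polynomial $J^\circ_{\lambda^*}$.

Since $\Psi$ is $W$-invariant, reflections in $x$ may be replaced by reflections in $y$ in the $y$-equations at $p=0$. These equations then read $\mathsf d^y_\xi\Psi=-\kappa^{-1}\mathsf d_\xi\Psi$, where
$$\mathsf d^y_\xi=\frac{\partial^y_\xi}{2\pi i}-\sum_{\alpha>0}(\alpha^\vee,\xi)\Big[\Big(\frac{a_0-\tilde a_0}{1-e(-v)}+\frac{\tilde a_0}{1-e(-v/2)}\Big)(1-s^y_\alpha)-\frac{a_0}2\Big].$$
This is Cherednik's operator for the roots $\alpha^\vee$ and $\alpha^\vee/2$, with multiplicities $\tilde a_0-a_0$ and $-2\tilde a_0$. It commutes with $\mathsf d$. Hence $\Psi(0,y)$ is a $W$-invariant holomorphic solution of the Heckman–Opdam hypergeometric system with spectral parameter $(\lambda+\rho)/\kappa$.

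We apply Opdam's summation theorem [Op1], [HS, Part I, Chapter 4]. It holds for generic multiplicities and for a spectral parameter whose pairings with all coroots are non-integral, which Lemma 2.3(1) guarantees. It says that such a solution equals its value at the origin times a sum of Harish-Chandra series weighted by the $c$-function.

In our variables the series have exponents $-\gamma/\kappa$, $\gamma\in-W(\lambda+\rho)$. The $c$-function is a nonzero constant times $\prod_{\alpha>0}C_{\alpha,0}((\alpha,\gamma)/\kappa)$. For $\gamma\in\mathcal E_\lambda$ the same coefficient can be read from the definition of $F_f$, because $E_\gamma(0)=1$. Thus
$$n_C(\gamma)=\mathrm{const}\cdot\Psi(0,0)\prod_{\alpha>0}C_{\alpha,0}\big((\alpha,\gamma)/\kappa\big).$$
By (3.5), $\Psi(0,0)$ is a nonzero constant, independent of $\lambda$, divided by $[C]_\lambda$.

So $\operatorname{res}F_f$ has leading term a nonzero multiple of $J^\circ_{\lambda^*}$, and its leading exponent must be $d_{\lambda^*}$. By the uniqueness in Lemma 2.2,
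$$\operatorname{res}F_f=\mathrm{const}\cdot\frac{J_{\lambda^*}}{[C]_\lambda\,J^\circ_\lambda(0)}.$$
Opdam's evaluation formula [HS, Part I, Chapter 3] is $J^\circ_\lambda(0)=\prod(\chi_j+a_j)/\chi_j$, over $\alpha>0$ and $0\le j<(\alpha^\vee,\lambda)$. Together with (2.5) it gives $[C]_\lambda J^\circ_\lambda(0)=G_\lambda/\Delta_\lambda$. Since $-W(\lambda+\rho)=W(\lambda^*+\rho)$, this proves (3.6), and (3.6) shows that $\operatorname{res}$ is bijective. ∎

We also need an orthogonality relation of the type found in [Ch1, DS, DE]. We include the short proof.

**Lemma 3.6.** *For $\lambda\in P_\ell$ we have $\sum_{\mu\in P_\ell}\Delta_\mu P_\lambda(-\mu-\rho)=Z\,\delta_{\lambda0}$.*

*Proof.* Put $\langle f\rangle=\sum_{\gamma\in\mathcal E}n_{A^-}(\gamma)f(\gamma)$. By (3.4), $\langle T_if\rangle=t_i\langle f\rangle$, and also $\langle\pi f\rangle=\langle f\rangle$. So this functional has the same $Y$-eigenvalues as $P_0=1$. By (2.7), $\langle P_\lambda\rangle=0$ for $\lambda\ne0$.

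It remains to show that $n_{A^-}$ has sum $\Delta_\mu$ over $\mathcal E_\mu$. Put $\mathcal A(\gamma)=\prod_{\alpha>0}A_{\alpha,0}(-(\alpha,\gamma)/\kappa)$. Since $[A^-]_\mu=1/\Delta_\mu$, (3.5) gives $n_{A^-}(\gamma)=\Delta_\mu\mathcal A(\gamma)/\mathcal A(-\rho)$ on $\mathcal E_\mu$.

If $\gamma=-w(\mu+\rho)\notin\mathcal E$, then a wall of $\Omega_+$ through $\mu$ separates $\mu+w^{-1}B$ from $\Omega_+$. In that case $\mathcal A(\gamma)=0$ by Lemma 2.3(3), so we may sum over the whole orbit. By Macdonald's identity [Ma, §5.5], $\sum_{w}\mathcal A(w\gamma)$ does not depend on $\gamma$. Taking $\mu=0$ shows that it equals $\mathcal A(-\rho)$. ∎

### 3.3 Proof of Theorem 2.4

**The formula up to a constant.** Assume first that the couplings are generic. Let $F'$ be the regular solution of the primed system with $\operatorname{res}F'=J'_\lambda$. By Theorem 3.5 and Lemma 3.2,
$$f(X)F'=f(\lambda+\rho')F'$$
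on the tube $\{b\in B\}$, for every $W$-invariant $f$. By $W$-invariance the same holds on $\{b\in-B\}$.

The operator $\mathsf S$ carries solutions on this last tube to solutions on the dual tube, and it turns $X^\varpi$ into $t(\varpi)$. By Lemma 3.4, $\mathsf SF'=F_g$, where $g$ is $W$-invariant and $f(Y)g=f(\lambda+\rho')g$.

By (2.8) the restrictions to $\mathcal E$ of the $P_\mu$, $\mu\in P_\ell$, are nonzero. They have distinct eigenvalues, so they form a basis of the invariant functions. Hence $g$ is a multiple of $P_{\lambda^*}$. Applying (3.6), we get nonzero constants $K_\lambda$ with
$$\mathsf S\frac{J'_\lambda}{G'_\lambda}=K_\lambda\sum_\mu\mathsf P_{\lambda\mu}\,\Delta_\mu\frac{J_\mu}{G_\mu},\qquad \mathsf P_{\lambda\mu}=\frac{P_\lambda(-\mu-\rho)}{P_\lambda(-\rho)}.$$

Apply $\mathsf S$ once more, use $\mathsf S^2J'_\lambda=J'_{\lambda^*}$, and take the coefficient of $J'_0$. This gives
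$$K_\lambda\sum_\mu\mathsf P_{\lambda\mu}\Delta_\mu K'_\mu=\delta_{\lambda0}.$$
The matrix $\mathsf P$ is invertible, so Lemma 3.6 forces $K'_\mu=1/(K_0Z)$ for all $\mu$. By symmetry $K_\lambda=K$ is independent of $\lambda$, and $KK'Z=1$.

This is the first formula in (2.9), with $K=S_{00}$. All terms are continuous in the couplings, so the formula and the relation $KK'Z=1$ hold for all positive couplings.

**Unitarity.** In the orthonormal bases, $\mathsf S$ has matrix $K\mathsf U$, where $\mathsf U_{\lambda\mu}=\sqrt{\Delta'_\lambda}\,\mathsf P_{\lambda\mu}\sqrt{\Delta_\mu}$. Duality (2.8) says $\mathsf U'=\mathsf U^{T}$. The formula for $\mathsf S^2$ then gives $(\mathsf U\mathsf U^T)_{\lambda\mu}=Z\delta_{\lambda^*\mu}$. Since $\overline{\mathsf U_{\lambda\mu}}=\mathsf U_{\lambda^*\mu}$, the matrix $\mathsf U/\sqrt Z$ is unitary.

In Case I we have $K=K'$, so $K^2Z=1$ and $\mathsf S$ is unitary. By Lemma 2.2, $\mathsf TJ_\lambda=e(d_\lambda)J_\lambda$ in Case I, and $\mathsf T^2J_\lambda=e(2d_\lambda)J_\lambda$ in Case II. The $d_\lambda$ are real, so the unitarity statements follow.

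**The constant.** The number $K$ is real. In Case I this was just seen. In Case II it holds because the $J_\lambda$ are real for $\tau\in i\mathbb R$ and $x\in V\cup iV$. Moreover $K$ is continuous and nonzero. By Poisson summation it tends to $|P/\ell L|^{-1/2}$ at zero coupling. Hence $K>0$, which finishes Case I.

In Case II let $\mathcal W(\tau)$ be the determinant expressing the $J_\lambda$ through the zero coupling solutions $p^{|\lambda|^2/2\ell}\mathfrak m_\lambda$. It has no zeros, and it changes by constants under $\Gamma(2)$. At $i\infty$ it behaves as $p^s$, where $s=\sum_\lambda(d_\lambda-|\lambda|^2/2\ell)$. Applying $\mathsf S$ and $\mathsf T$ gives similar behaviour at the other two cusps.

Since $t\sim16p^{1/2}$ and $t(-1/\tau)=1-t$, we get $\mathcal W=(t/16)^{2s}(1-t)^{2s'}$. The zero coupling $S$-matrix has finite order, so
$$|\det S|=|\mathcal W'(-1/\tau)/\mathcal W(\tau)|=256^{s-s'}.$$
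On the other hand $|\det S|=(K\sqrt Z)^{|P_\ell|}\prod_\mu\|J'_\mu\|/\|J_\mu\|$. This determines $K$ as in (2.9). ∎

## 4 Conclusions

Theorem 2.4 gives the full monodromy of the polynomial solutions of the multi-particle quantum Painlevé VI equation. Its connection coefficients are the multivariable $q$-Racah polynomials of [DS]. For a general root system, the theorem identifies the analytic action of the modular group with Cherednik's difference Fourier transform [Ch1]. It also gives the diagonal matrix of Gamma functions relating the two, and $q$ need not be a root of unity.

Theorem 3.5 provides, for the sixth equation, a correspondence of KZ type of the kind asked about in [MB]. The norms $\|J_\lambda\|$ are affine inner product identities in the sense of [Ki2]. The conjecture there is phrased for intertwining operators, and we have not compared normalizations.

We have not treated the confluent equations II–V, nor solutions that are not theta functions.

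## A Proofs

### A.1 Theorem 3.1

We use the following classical identities, in which $\omega=\tilde n+n\tau$ is any point congruent to $\omega_r$:
$$\phi_r(u,v)=e(nv)\,\phi_0(u-\omega,v),\qquad 2\pi i\,\partial_\tau\phi_r=-\partial_u\partial_v\phi_r,\tag{A.1}$$
$$\phi_r(u,v-\tau)=\pm e(-u)\phi_r(u,v),\qquad\phi_r(u,v+1)=\pm\phi_r(u,v).\tag{A.2}$$
In (A.2) the first sign is minus exactly for $r=1,2$, and the second exactly for $r=2,3$.

*Flatness.* We have $\partial^y_\xi D_{\tilde\xi}=\partial^y_{\tilde\xi}D_\xi$, and (A.1) gives $\partial_\xi^yM=-4\pi i\,\partial_\tau D_\xi$. Together with (3.1), this shows that the operators in (3.2) commute.

*Quasi-periodicity.* Put $(\mathsf L_cF)(x)=e(\frac12\ell\tau|c|^2+(c,\ell x-y))F(x+\tau c)$. The ratio $\delta(x+\tau c)/\delta(x)$ is a constant times $e(-\frac12h\tau|c|^2-h(c,x))$. Therefore $\mathsf L_c$ commutes with $\delta^{-1}(\kappa\partial^y_\xi+\partial_\xi)\delta$ and with $\delta^{-1}(4\pi i\kappa\partial_\tau-\partial^2)\delta$.

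By (A.1), $\mathsf L_c\phi_\alpha s_\alpha=\phi_\alpha s_\alpha\mathsf L_{s_\alpha c}$, and likewise for $\partial_u\phi_\alpha$. So the operators preserve the quasi-periodicity conditions.

*Absence of poles in $x$.* In this paragraph $D_\xi$ and $M$ denote the operators conjugated by $\delta$, and $F$ is a holomorphic section. On the hyperplane $(\alpha,x)=\omega$ we have $s_\alpha x=x-\omega\alpha^\vee$, with $\omega\alpha^\vee\in L+\tau L$. Hence $F(s_\alpha x)=e(-nv)F(x)$ there; for special roots this uses that $\ell$ is even.

By (A.1), the residue of $\phi_\alpha s_\alpha F$ cancels the residue coming from $\partial_\xi\log\delta$. So $D_\xi F$ is entire, and $(\kappa\partial^y_\xi+D_\xi)F$ is again a section. Applying $D_i$ to this section gives, modulo entire functions,
$$MF\equiv\sum_iD_i^2F\equiv\kappa\sum_i(\partial^y_iD_i)F=-2\kappa\sum_{\alpha>0}(\partial_v\phi_\alpha)s_\alpha F .$$
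The residue at $u=\omega$ is $-4\pi i\kappa\,n\,k_{\alpha,r}F$. This equals the residue of $4\pi i\kappa(\partial_\tau\log\delta)F$. So the second operator in (3.2) also maps sections to sections.

*Symmetries.* The symmetries $w$ and $X^\varpi$ are clear. By (A.2),
$$e^{-\varpi}D_\xi(y)\,e^{\varpi}=D_\xi(y-\tau\varpi)+2\pi i(\varpi,\xi).$$
Taking the coefficient of $1\in W$ in (3.1) expresses $U$ through the products $\phi_\alpha(u,v)\phi_\alpha(-u,v)$ and $\wp$. So $U$ is periodic and modular of weight two. The claim for $t(\varpi)$ now follows by summing squares.

For $\mathsf S$, put $z=\kappa x-y$ and $g=e(-|z|^2/2\kappa\tau)$. Let a bar refer to the primed couplings and the variables $(x/\tau,y/\tau,-1/\tau)$. The modular law $\bar\phi_\alpha=\tau e(-uv/\tau)\phi_\alpha$ gives
$$g^{-1}D_\xi\,g=\tau^{-1}\bar D_\xi-2\pi i(\xi,\bar z),$$
which settles the $y$-equations. A direct computation gives
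$$\sum_i(\bar D_i\bar z_i+\bar z_i\bar D_i)=2\kappa\sum_i\bar x_i\bar\partial_i-2\sum_i\bar y_i\bar D_i+\kappa N.$$
Hence
$$g^{-1}(4\pi i\kappa\partial_\tau-M)g=\frac{4\pi i\kappa\partial_{\bar\tau}-\bar M}{\tau^2}-\frac{4\pi i}\tau\sum_i\bar y_i(\kappa\bar\partial^y_i+\bar D_i)+\frac{2\pi i\kappa N}\tau .$$
The factor $(-i\tau)^{-N/2}$ removes the last term. The relation $\mathsf SX^\varpi=t(\varpi)\mathsf S$ follows by computing $g(y)/g(y-\tau\varpi)$. ∎

### A.2 Triangularity

For $\xi\in V$ let $o_\lambda(\xi)$ be the minimum of $j+(\mu,\xi)$ over the exponents $(\mu,j)$ of $\mathfrak m_\lambda$. Then $(\mu,j)\preceq\lambda$ means that $j+(\mu,\xi)\ge o_\lambda(\xi)$ for all $\xi$.

This set of pairs is convex, and it is invariant under the group $W\ltimes L$ that permutes the exponents of each $\mathfrak m_\mu$. So for $\mu\in\Omega$, the relations $(\mu,j)\preceq\lambda$ and $(\tilde\mu,\tilde j)\preceq\mu$ imply $(\tilde\mu,j+\tilde j)\preceq\lambda$.

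Let $x=x_0+\tau\xi$ with $x_0\in V$ and $\xi$ generic. Keep $y$ fixed and let $\tau\to i\infty$. By quasi-periodicity, $\phi_r$, $\wp$ and the logarithmic derivatives of $\delta$ stay bounded. The functions $\mathfrak m_\mu$ and $\Theta_\mu$, their derivatives and their reflections are $O(|p|^{o_\mu(\xi)})$.

Taking Fourier coefficients in $x_0$, we see that our operators send $\mathfrak m_\mu$ and $\Theta_\mu$ to series dominated by $\mu$.

*Proof of Lemma 2.2.* Let $\mathcal L=\delta^{-1}(p\partial_p+H/8\pi^2\kappa)\delta$. By Appendix A.1 at $y=0$, it acts on the bundle $\Theta(0)^W$, which has the frame $\{\mathfrak m_\mu\}_{\mu\in P_\ell}$. At $p=0$ it reduces to the trigonometric Calogero–Sutherland operator. Hence $\mathcal L\mathfrak m_\mu+d_\mu\mathfrak m_\mu$ is a combination of the $p^j\mathfrak m_{\tilde\mu}$ with $(\tilde\mu,j)\preceq\mu$ and $(\tilde\mu,j)\ne(\mu,0)$.

The coefficient of $p^{d_\lambda+j}\mathfrak m_\mu$ in $J_\lambda$ is thus found recursively, by dividing by $d_\lambda+j-d_\mu$. Take $\xi=-(\mu+\rho)/\kappa$. Then $-\ell\xi\in\Omega_+$, so $o_\lambda(\xi)=(\lambda,\xi)$. The relation $(\mu,j)\preceq\lambda$ gives $\kappa j\ge(\mu-\lambda,\mu+\rho)$, that is,
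$$2\kappa(d_\lambda+j-d_\mu)\ge|\lambda-\mu|^2.$$
So the denominators are positive for $(\mu,j)\ne(\lambda,0)$, for all nonnegative couplings. The singularity at $p=0$ is regular, so the series converge and depend continuously on the couplings. Their leading terms are linearly independent, so they form a basis. ∎

*End of the proof of Lemma 3.2.* Let $V_j$ be the span of the $e^{\tilde\mu}$ with $\tilde\mu\in\Lambda$ and $(\tilde\mu,j)\preceq\mu$. It is $\mathsf d$-invariant and contains $E_\gamma$.

Let $u$ be the coefficient of $e((c,y)+j\tau)$ in the coordinate vector of $\Phi_\gamma/\Pi_\gamma$. By induction on the monomials, the $y$-equations give $(\mathsf d_\xi-(\gamma-\kappa c,\xi))u\in V_j$ for all $\xi$. By (G), $\gamma-\kappa c$ is not an eigenvalue of $\mathsf d$ modulo $V_j$. So $u\in V_j$. ∎

### A.3 Lemma 3.3

Write $\hat\alpha_i=\alpha^\vee+n$, $v=v_i$ and $\sigma=e^{-n\alpha}s_\alpha$.

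*Local solutions at a mirror.* For $l\in\mathbb Z$, let $r_l$ be the multiple of $X^{l\alpha}s_i$ that acts as $\sigma$ on the fibres over $v=l$. It is an involution. By (A.2), the system has a simple pole at $v=l$ with residue $-\epsilon\sigma$, where $\epsilon=a+(-1)^l\tilde a$.

Generically $2\epsilon\notin\mathbb Z$. Near a generic point of the mirror, every solution is then of the form
$$(v-l)^{-\epsilon}F_++(v-l)^{\epsilon}F_-,\qquad F_\pm\text{ holomorphic},\quad r_lF_\pm=\pm F_\pm.$$

*Only two terms occur.* Let $\mathsf c_l$ denote continuation through $l<v<l+1$. By the local form, $\mathsf c_l-\mathsf c_{l-1}=2i\sin(\pi\epsilon)\,r_l$. So all the $s_i\mathsf c_l$ are congruent to $T_i=s_i\mathsf c_0$ modulo the algebra spanned by the $X^\varpi$.

We also have $\mathsf c_0X^\varpi=X^\varpi\mathsf c_{-(\alpha^\vee,\varpi)}$. Hence $T_iX^\varpi-(s_iX^\varpi s_i)T_i$ lies in that algebra. Applying this to $\Phi_\gamma$ and using (G), we find that $T_i\Phi_\gamma$ involves only $\Phi_\gamma$ and, if $s_i\gamma\in\mathcal E$, $\Phi_{s_i\gamma}$.

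*Reduction to one variable.* Since $\Pi_{s_i\gamma}=e(\chi v)\Pi_\gamma$, both coefficients can be computed on the face where $p_j=0$ for all $j\ne i$. Put $Q=\pi(a\cos\pi v+\tilde a)/\sin\pi v$. By (A.2), on this face
$$\delta^{-1}D_\xi\,\delta=2\pi i\,\mathsf d_\xi+\kappa(\alpha^\vee,\xi)(Q+\pi ia)\sigma .$$
Letting $\operatorname{Im}v\to\infty$ in the symmetry $s_i$ gives
$$\mathsf d_\xi\sigma=\sigma\big(\mathsf d_{s_\alpha\xi}-n(\alpha,\xi)\big)-(\alpha,\xi)\,a/\nu.$$
So the span of $E_\gamma$ and $\sigma E_\gamma$ is invariant. By uniqueness on the face, $\Phi_\gamma/\Pi_\gamma=U_1E_\gamma+U_2\,\sigma E_\gamma$, where
$$\partial_vU_1=-(Q-\pi ia)U_2,\qquad \partial_vU_2=2\pi i\chi U_2-(Q+\pi ia)U_1,\qquad (U_1,U_2)\to(1,0).$$

Now set $x=0$, where $E_\gamma$ and $\sigma E_\gamma$ both equal $1$. The function $\psi_\chi=e^{-\pi i\chi v}(U_1+U_2)$ satisfies
$$(\partial_v-Q)(\partial_v+Q)\psi+\pi^2(\chi^2-a^2)\psi=0,\qquad \psi_\chi\sim e^{-\pi i\chi v}\quad(\operatorname{Im}v\to\infty).$$
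Up to the common $s_i$-invariant factor $e^{\pi i\chi v}\Pi_\gamma$, the solutions $\Phi_\gamma$ and $\Phi_{s_i\gamma}$ become $\psi_\chi$ and $\psi_{-\chi}$. These are well defined and independent by Lemma 2.3(1). The operator $T_i$ becomes the half-turn $v\mapsto e^{-\pi i}v$.

*The coefficients.* The function $\sin^{a+\tilde a}(\pi v/2)\cos^{a-\tilde a}(\pi v/2)\,\psi$ solves Gauss's equation in $\sin^2(\pi v/2)$, with parameters $(-a-\chi,\,-a+\chi;\,\frac12-a-\tilde a)$. By Gauss's connection formula, the solutions with exponents $-a-\tilde a$ and $1+a+\tilde a$ at $v=0$ are proportional to
$$\sum_\pm C(\pm\chi)\psi_{\pm\chi}\quad\text{and}\quad\sum_\pm C^*(\pm\chi)\psi_{\pm\chi},\qquad C^*(\chi)=\frac{\Gamma(\chi)\Gamma(\frac12+\chi)}{\Gamma(1+\chi+a)\Gamma(\frac12+\chi+\tilde a)} .$$
They are eigenvectors of the half-turn, with eigenvalues $t_i$ and $-t_i^{-1}$.

The ratio $f^*=C^*/C$ satisfies $f^*(-\chi)/f^*(\chi)=-A(-\chi)/A(\chi)$. Also $A(\chi)+A(-\chi)=t_i+t_i^{-1}$. So the operator
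$$f(\chi)\mapsto t_if(\chi)+A(\chi)\big(f(-\chi)-f(\chi)\big)$$
has the eigenvectors $1$ and $f^*$ with these same eigenvalues. It is therefore the half-turn, written on coefficients in the basis $C(\pm\chi)\psi_{\pm\chi}$.

This is the asserted formula for generic $\chi$. It holds at our values of $\chi$ by continuity, in view of (2.5). ∎

### A.4 The algebraic form (2.4)

Put $\mathsf e=\wp(\omega_1)-\wp(\omega_3)$. Classically,
$$(\partial_xz)^2=4\mathsf e\,z(z-1)(z-t),\qquad 4\pi i\,\partial_\tau t=4\mathsf e\,t(t-1).$$
The function $4\pi i\,\partial_\tau z-2(\partial_x\log\vartheta_0)\,\partial_xz$ is even and elliptic, with a fourth order pole at $x=0$. So it is a quadratic polynomial in $z$. Its values at $z=0,1,t$ identify it as $4\mathsf e\,z(z-1)$.

Let $\psi_0=\delta\prod_i\vartheta_0(x_i)^{2m}$. Up to a function of $\tau$,
$$\psi_0=\prod_{i<j}(z_i-z_j)^k\prod_i\vartheta_0(x_i)^\kappa\,z_i^{g_3/2}(z_i-1)^{g_1/2}(z_i-t)^{g_2/2}.$$
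Apply Appendix A.1 with level zero and with $g_0$ replaced by $g_0+2m$. Theta functions of level zero are constant. Hence, up to a function of $\tau$,
$$\psi_0^{-1}(H-4\pi i\kappa\partial_\tau)\psi_0=2m(2g_0+2m-1)\sum_i\wp(x_i).$$
Substituting $\psi=\psi_0\Phi$ in (2.3) and dividing by $4\mathsf e$ gives (2.4). ∎
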